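\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem*{corollaryA}{Corollary A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{Systolic groups are exact, fit or not}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Blufstein, Chepoi, Gui and Osajda proved Yu's Property A for uniformly locally
finite systolic complexes that are \emph{fit}. We give a short elementary proof
of their theorem. It makes no use of fitness, so it also answers their question
about general systolic complexes and shows that all systolic groups are exact.
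The only tool is the breadth-first ordering of the spheres around a vertex.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
A metric space of bounded geometry that embeds coarsely into a Hilbert space
satisfies the coarse Baum--Connes conjecture. This is a theorem of Yu
\cite{Yu00}, who also isolated a F\o lner-type condition, \emph{Property A},
that produces such an embedding (Definition~\ref{d:A}). For a finitely generated
group, Property A is equivalent both to exactness and to boundary amenability
\cite{HR00,Oza00,GK02}.

Systolic complexes \cite{Che00,Hag03,JS06} are simplicial analogues of
nonpositively curved spaces. They are the flag complexes over the \emph{bridged}
graphs of \cite{SC83,FJ87}. Blufstein, Chepoi, Gui and Osajda \cite{BCGO26a}
call a systolic complex \emph{fit} if the levels
$\{x: d(u,x)=k,\ d(x,v)=d(u,v)-k\}$ of its intervals are quasi-isometric to
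segments, with uniform constants. Their main theorem gives Property A for fit
complexes that are uniformly locally finite, and in their last section they ask
whether fitness is needed. We give a simpler proof of that theorem, in which
intervals never appear.

\begin{mtheorem}
Every uniformly locally finite systolic complex, fit or not, has Yu's Property A.
\end{mtheorem}

The orbit map of a proper action is a coarse embedding, and among spaces of
bounded geometry Property A pulls back along coarse embeddings (see
\cite{Wil09}). This gives the following.

\begin{corollaryA}
A finitely generated group with a proper action on a uniformly locally finite
systolic complex is exact. In particular, all systolic groups are exact.
\end{corollaryA}

The applications in \cite{BCGO26a}, for instance to the large-type Artin groups
systolized in \cite{HO20}, therefore need no verification of fitness.
Corollary~A also covers groups with finite graphical $C(6)$ presentations, which
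are systolic by \cite{OP18} and were left open in \cite{BCGO26a}.

\subsection{Related results}
The only earlier proof that we know for all fit complexes is the one in
\cite{BCGO26a}. It moves a ball towards a base vertex along normal clique paths.
An induction on quasi-medians shows that the image lands in a single interval,
fitness bounds the size of the image, and a criterion of \v{S}pakula and Wright
\cite{SW17} gives Property A. The same authors later bounded the
Assouad--Nagata dimension for the smaller class of complexes with almost flat
intervals \cite{BCGO26b}.

We keep from \cite{SW17,BCGO26a} the plan of moving a ball towards a base vertex
and counting its image, but the map and the count are different. Three further
ideas are borrowed. Lemma~\ref{l:bfs}, on breadth-first search, is due to Chepoi
\cite{Che97}. Shortening a path at its least vertex is a classical way to use an
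elimination ordering of a chordal graph \cite{RTL76}. Sending a vertex to the
extreme element of its ball in a linear order comes from the theory of weak
colouring numbers and neighbourhood covers \cite{KY03,GKS17}. The new step is
Lemma~\ref{l:valley}, which makes the last two ideas work in the spheres of a
bridged graph, although these spheres need not be chordal.

\subsection{Organization}
Section~\ref{s:prelim} fixes notation and quotes two classical local properties
of bridged graphs. They are the only results used without proof in establishing
the Main Theorem. In Section~\ref{s:bfs} we order the spheres around a base
vertex and show that certain walks, called valleys, collapse when they are
projected towards that vertex. In Section~\ref{s:proof} we send each vertex to
the largest point in a projection of its $r$-ball. The collapse of valleys
forces this map to take only $O(r)$ values on any $r$-ball, and Property A
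follows. Section~\ref{s:final} contains a variant and a question.

\section{Preliminaries}\label{s:prelim}

\subsection{Graphs}
Graphs $G=(V,E)$ are simple and connected, and $d$ is the path metric on $V$.
The ball and the sphere of radius $r$ about $v$ are $B_r(v)$ and $S_r(v)$. We
write $u\sim v$ if $u$ and $v$ are adjacent, and $u\simeq v$ if they are
adjacent or equal. A \emph{walk} of length $k$ is a sequence
$(v_0,\dots,v_k)$ with $v_0\simeq v_1\simeq\dots\simeq v_k$; repetitions are
allowed. A subgraph is \emph{isometric} if its own path metric agrees with $d$.

\begin{definition}[Bridged/systolic]
A graph is \emph{bridged} if it has no isometric cycle of length greater than
$3$. A \emph{systolic complex} is the flag complex of a bridged graph. It is
\emph{uniformly locally finite} if the degrees in this graph are bounded. As a
metric space, the complex is identified with $(V,d)$.
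\end{definition}

An induced cycle of length $4$ or $5$ is isometric, so a bridged graph contains
neither. We also need two standard facts. The first is immediate from the
convexity of balls \cite{SC83,FJ87}, and the second is the triangle condition
\cite{Che89}; see also \cite{Che00}.

\begin{lemma}\label{l:classical}
Let $x_0$ be a vertex of a bridged graph and let $n\ge1$.
\begin{itemize}
\item[\textup{(INC)}] If $a,b\in S_{n-1}(x_0)$ have a common neighbour in
$S_n(x_0)$, then $a\simeq b$.
\item[\textup{(TC)}] Two adjacent vertices of $S_n(x_0)$ have a common neighbour
in $S_{n-1}(x_0)$.
\end{itemize}
\end{lemma}

\subsection{Yu's Property A}
We verify the definition directly, in the form used in \cite{BCGO26a}.

\begin{definition}\label{d:A}
The space $(V,d)$ has \emph{Property A} if for all $\epsilon,R>0$ there are a
number $S>0$ and finite nonempty sets $A_x\subseteq B_S(x)\times\mathbb N$, for
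$x\in V$, such that
\[
|A_x\triangle A_{x'}|\le\epsilon\,|A_x\cap A_{x'}|
\qquad\text{whenever } d(x,x')\le R.
\]
\end{definition}

\section{Breadth-first orders in bridged graphs}\label{s:bfs}

In this section and the next, $G=(V,E)$ is a bridged graph with degrees at most
$\Delta$. Fix a base vertex $x_0$, and write $h(v)=d(x_0,v)$ and $S_n=S_n(x_0)$.

We order each of the finite sets $S_n$ linearly, by induction on $n$. Suppose
$S_{n-1}$ has been ordered. For $v\in S_n$, let $f(v)$ be the least neighbour of
$v$ in $S_{n-1}$. Order $S_n$ according to the value of $f$, breaking ties
arbitrarily. Then $f$ is \emph{monotone}: $u\le v$ implies $f(u)\le f(v)$.
Vertices of different spheres are never compared. For $h(v)\ge n\ge0$, define
the \emph{projection}
\[
\pi_n(v)=f^{\,h(v)-n}(v)\in S_n .
\]

\begin{lemma}[Chepoi \cite{Che97}]\label{l:bfs}
Let $u,v\in S_n$ with $n\ge1$. If $u\le v$ and $u\simeq v$, then $f(v)\sim u$.
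\end{lemma}

\begin{proof}
We use induction on $n$. The claim is clear if $n=1$ or $u=v$. Otherwise put
$a=f(u)$ and $b=f(v)$, and suppose that $b\nsim u$. Then $a\ne b$, so $a<b$ by
monotonicity, and $a\nsim v$ by the minimality of $b$.

By (TC), $u$ and $v$ have a common neighbour $z\in S_{n-1}$. We have $a,b\le z$
by minimality, and $a\simeq z\simeq b$ by (INC). By induction, the vertex
$f(z)\in S_{n-2}$ is adjacent to both $a$ and $b$. If $a\sim b$, then $a,u,v,b$
is an induced $4$-cycle. If $a\nsim b$, then $a,u,v,b,f(z)$ is an induced
$5$-cycle. Both are impossible.
\end{proof}

\begin{lemma}\label{l:shortcut}\leavevmode
\begin{enumerate}
\item Let $(v,u,w)$ be a walk in $S_n$, $n\ge1$, with $u\le v$ and $u\le w$.
Then $f(v)\simeq f(w)$. In particular, $f$ preserves the relation $\simeq$
on $S_n$.
\item If $u\sim v$ and $h(u),h(v)\ge n$, then $\pi_n(u)\simeq\pi_n(v)$.
\end{enumerate}
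\end{lemma}

\begin{proof}
(1) By Lemma~\ref{l:bfs}, both $f(v)$ and $f(w)$ are neighbours of $u$, so (INC)
applies. For the last assertion take $w=u$.

(2) If $h(u)=h(v)$, apply (1) repeatedly. If $h(v)=h(u)+1$, then $f(v)\simeq u$
by (INC), and we apply (1) repeatedly to this pair instead.
\end{proof}

\begin{definition}[Valley]
A \emph{valley} is a walk $(v_0,\dots,v_k)$ contained in one sphere $S_m$ and
such that $v_i\le\min\{v_0,v_k\}$ for all $0<i<k$.
\end{definition}

\begin{lemma}[Valleys collapse]\label{l:valley}
If $(v_0,\dots,v_k)$ is a valley in $S_m$ and $k\le t\le m$, then
$f^t(v_0)\simeq f^t(v_k)$.
\end{lemma}

\begin{proof}
We use induction on $k$. If $k\le1$, the claim holds because $f$ preserves
$\simeq$. If $k\ge2$, let $v_i$ be least among $v_1,\dots,v_{k-1}$. Then
$v_i\le v_{i-1}$ and $v_i\le v_{i+1}$, so $f(v_{i-1})\simeq f(v_{i+1})$ by
Lemma~\ref{l:shortcut}(1). Deleting the term $f(v_i)$ from
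$(f(v_0),\dots,f(v_k))$ therefore leaves a walk of length $k-1$ in $S_{m-1}$.
This walk is a valley because $f$ is monotone. Apply the induction hypothesis to
it, with $t-1$ in place of $t$.
\end{proof}

\section{The proof of the Main Theorem}\label{s:proof}

We begin with a criterion that holds for any graph. It is a special case of
Dranishnikov's theorem that polynomial dimension growth implies Property A
\cite{Dra06}; see also \cite{Oza12,SW17}. We include a direct proof, by the
standard device of exponentially decaying weights.

\begin{proposition}\label{p:criterion}
Suppose there is a constant $C$ such that, for every integer $r\ge1$, some map
$g\colon V\to V$ satisfies
\[
d(x,g(x))\le Cr\quad\text{and}\quad|g(B_r(x))|\le Cr
\qquad\text{for all }x\in V.
\]
Then $(V,d)$ has Property A.
\end{proposition}

\begin{proof}
Given $\epsilon,R>0$, choose $q>1$ with $q^{2R}<1+\epsilon$. Take an integer
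$r>2R$ and the corresponding map $g$. For $s\le r$ consider the finite set
\[
A_x(s)=\{(g(y),i)\in V\times\mathbb N:\ y\in V,\ 1\le i\le q^{\,s-d(x,y)}\}
\ \subseteq\ g(B_r(x))\times\mathbb N .
\]
Its fibre over $z\in g(B_r(x))$ has $\lfloor q^{\,s-d(x,g^{-1}(z))}\rfloor$
elements. There are at most $Cr$ such $z$, and one of them is $g(x)$. Hence
\[
|A_x(r)|\le q^{2R}\bigl(|A_x(r-2R)|+Cr\bigr)
\quad\text{and}\quad
|A_x(r-2R)|\ge\lfloor q^{\,r-2R}\rfloor .
\]
Put $A_x=A_x(r-R)\subseteq B_{(C+1)r}(x)\times\mathbb N$. If $d(x,x')\le R$,
then both $A_x$ and $A_{x'}$ contain $A_x(r-2R)$ and are contained in $A_x(r)$.
Thus
\[
\frac{|A_x\triangle A_{x'}|}{|A_x\cap A_{x'}|}
\le\frac{|A_x(r)|}{|A_x(r-2R)|}-1
\le q^{2R}\Bigl(1+\frac{Cr}{\lfloor q^{\,r-2R}\rfloor}\Bigr)-1,
\]
which is less than $\epsilon$ once $r$ is large.
\end{proof}

Now fix an integer $r\ge1$. For $y\in V$ and $0\le n\le h(y)-r$, the projection
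$\pi_n$ is defined on all of $B_r(y)$, and we set
\[
g_n(y)=\max\pi_n(B_r(y)).
\]

\begin{proposition}\label{p:count}
If $0\le n\le h(x)-6r$, then $|g_n(B_r(x))|\le(2r+1)(\Delta+1)$.
\end{proposition}

\begin{proof}
Put $m=n+4r$. Since $m\le h(x)-2r$, the map $g_m$ is defined on $B_r(x)$. Since
$f$ is monotone, $g_n=f^{4r}\circ g_m$ there.

For $y\in B_r(x)$, follow a geodesic from $x$ to $y$, and then a geodesic from
$y$ to a vertex of $B_r(y)$ that projects to $g_m(y)$. Both geodesics lie in
$B_r(y)$. By Lemma~\ref{l:shortcut}(2), applying $\pi_m$ gives a walk $P_y$ in
$S_m$ from $\pi_m(x)$ to $g_m(y)$. It has length at most $2r$, and none of its
terms exceeds $g_m(y)$. Among these walks, fix one whose endpoint is largest,
and call it $P$.

Let $y\in B_r(x)$, and let $w$ be the first term of $P$ with $w\ge g_m(y)$. Such
a term exists because the endpoint of $P$ is one. Going backwards along $P_y$
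and then along $P$ as far as $w$, we obtain a valley of length at most $4r$ from
$g_m(y)$ to $w$. Lemma~\ref{l:valley} gives
\[
g_n(y)=f^{4r}(g_m(y))\simeq f^{4r}(w).
\]
There are at most $2r+1$ possibilities for $w$, and each leaves at most
$\Delta+1$ possibilities for $g_n(y)$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $G$ be the $1$-skeleton of the complex and let $r\ge1$. For $y\in V$, let
$n(y)$ be the integer multiple of $r$ with $7r\le h(y)-n(y)<8r$. Define
\[
g(y)=\begin{cases}
g_{n(y)}(y)&\text{if } n(y)\ge0,\\
x_0&\text{otherwise.}
\end{cases}
\]
In the first case $g(y)=\pi_{n(y)}(v)$ for some $v\in B_r(y)$, so
$d(y,g(y))\le r+h(v)-n(y)\le10r$. In the second case $d(y,g(y))=h(y)<8r$.

As $y$ ranges over a ball $B_r(x)$, the number $n(y)$ takes at most three
values, and each of them is at most $h(x)-6r$. A negative value contributes only
$x_0$ to $g(B_r(x))$, and Proposition~\ref{p:count} applies to the other values.
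Hence
\[
|g(B_r(x))|\le3(2r+1)(\Delta+1)\le9(\Delta+1)r .
\]
Proposition~\ref{p:criterion}, with $C=10(\Delta+1)$, completes the proof.
\end{proof}

\section{Final remarks and further questions}\label{s:final}

The last section of \cite{BCGO26a} also asks about the $C(4)$--$T(4)$ condition.
For finitely presented groups, a small change in the argument settles this too.
A \emph{median} of three vertices is a vertex that lies on a geodesic between
each two of them. A graph is \emph{hereditary modular} if in every isometric
subgraph any three vertices have a median. Hoda \cite{Hod20} showed that a group
with a finite $C(4)$--$T(4)$ presentation acts geometrically on a quadric
complex, whose $1$-skeleton is hereditary modular. Such groups are therefore
exact, by the following.

\begin{proposition}
Hereditary modular graphs of bounded degree have Property A.
\end{proposition}

\begin{proof}
Define the orders, $f$ and $\pi_n$ as in Section~\ref{s:bfs}. Taking medians
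with $x_0$ shows two things. First, no edge lies within a sphere, so the graph
is bipartite. Second, two distinct vertices of $S_n$ with a common neighbour in
$S_{n+1}$ also have one in $S_{n-1}$.

For $u,v\in S_n$, let $u\simeq v$ now mean that $u=v$ or that $u$ and $v$ have a
common neighbour in $S_{n+1}$, and define walks in spheres accordingly. Then
(INC) holds by definition, and the second fact above replaces (TC). The proof of
Lemma~\ref{l:bfs} is unchanged up to its final contradiction, which becomes the
following. If $w\in S_{n+1}$ is adjacent to $u$ and $v$, then $w,u,a,f(z),b,v$
is an induced $6$-cycle. In a bipartite graph such a cycle is isometric, but its
three alternate vertices have no median in it. The rest of
Sections~\ref{s:bfs} and~\ref{s:proof} applies word for word, with $\Delta^2+1$
in place of $\Delta+1$.
\end{proof}

The fibres of the map $g$ in the proof of the Main Theorem partition $V$ into
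sets of diameter at most $20r$, and each $r$-ball meets at most $9(\Delta+1)r$
of them. So the asymptotic dimension growth, in the sense of \cite{Dra06}, is at
most linear. Our argument does not give a bound independent of $r$. For
complexes with almost flat intervals such a bound is proved in \cite{BCGO26b}.

\begin{question}
Does every uniformly locally finite systolic complex have finite asymptotic
dimension?
\end{question}

\end{document}
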